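\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\hol}{\mathfrak{h}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

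\begin{document}

\title{The minimal thickness of a vortex sheet}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how close a weak solution of the planar Euler equations can stay to a vortex sheet. If the initial sheet has non-vanishing strength and H\"older exponent $a>1$, then for every $s<a$ there are admissible solutions whose vorticity lies in a layer of width $t^s$. For $s>a$, in at least one direction of time, no weak solution stays this close to a regular sheet. The lower bound also holds for the Navier--Stokes equations, uniformly for small viscosity.
\end{abstract}

\maketitle

\section{Introduction}

A vortex sheet is a curve across which the tangential velocity of a fluid jumps. We consider such data for the equations
\begin{equation}\label{NS}
\partial_tu+\dv(u\otimes u)+\nabla P=\nu\Delta u,\qquad \dv u=0,\qquad u|_{t=0}=u_0
\end{equation}
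in the plane, mainly in the Euler case $\nu=0$. A \emph{weak solution} is a divergence-free field $u\in L^2_{loc}(\R^2\times[0,T))$ which satisfies \eqref{NS}, including the initial condition, when tested with $\nabla^\perp\varphi$ for $\varphi\in C^\infty_c(\R^2\times[0,T))$.

We identify $\R^2$ with $\C$, so that $x\cdot y=\operatorname{Re}(x\bar y)$ and $\nabla^\perp=i\nabla$, and we put $\T=\R/2\pi\mathbb Z$. For $0<\theta<1$ and $M\geq1$ let
$$
\cC(\theta,M)=\bigl\{z:\T\to\C\ :\ \|z\|_{C^{1+\theta}}\leq M,\ |z(\alpha)-z(\beta)|\geq M^{-1}|\alpha-\beta|\bigr\}.
$$
A \emph{regular sheet} is an element of one of these classes. Its vorticity is the push-forward $z_\#d\alpha$, its strength is $\gamma=1/|z_\alpha|$, and its velocity is
$$
U_z(x)=\frac{i}{2\pi}\int_\T\frac{x-z(\beta)}{|x-z(\beta)|^2}\,d\beta .
$$
Up to a reflection and a change of the unit of time, every simple closed $C^{1+\theta}$ curve with a non-vanishing $C^\theta$ strength has this form. Let $B[z](\alpha)$ be the principal value of the same integral at $x=z(\alpha)$. A moving sheet solves the Euler equations if it obeys the Birkhoff--Rott equation
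\begin{equation}\label{BR}
\partial_tz=B[z].
\end{equation}
This equation is locally solvable for analytic data \cite{SSBF}, but it is ill-posed in H\"older and Sobolev spaces because of the Kelvin--Helmholtz instability \cite{CO,DR}. Lebeau \cite{Le}, Kamotski--Lebeau \cite{KL} and Wu \cite{Wu06} proved that regular solutions are analytic in the interior of their time interval, and Wu showed that only half of the initial data can be prescribed. In the list of open questions in \cite{Wu02} she suggests that a sheet generally ceases to be a curve at once, and that one should study layers or viscous flows instead. We address the quantitative form of this question: \emph{how thick must the sheet become?}

\subsection*{Weak solutions and turbulent layers}

Global weak solutions with datum $U_{z_0}$ exist by Delort's theorem \cite{De}, which does not describe their geometry. The same is true of the recent constructions of admissible solutions for general data \cite{CZZ,Adm}. Here \emph{admissible} means that the energy does not exceed its initial value.

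Geometric information has come from convex integration \cite{DS}. Sz\'ekelyhidi \cite{Sz} constructed admissible solutions in which a flat sheet opens into a turbulent layer of width $ct$. After the work on curved interfaces in the Muskat problem \cite{CCF,FS}, Mengual and Sz\'ekelyhidi \cite{MS} obtained such a layer for closed $C^{5+\theta}$ curves with $C^{4+\theta}$ strength of arbitrary sign. Armegioiu \cite{Ar} recently proved that their initial dissipation rate is the largest possible. These results concern layers that grow linearly. On the other side, the rigidity theorems of Lebeau and Wu concern exact solutions of \eqref{BR}, and do not apply to a layer of positive width, however thin. We know of no earlier lower bound on the width.

To state a bound that covers all weak solutions, we measure the distance from the flow to a class of regular sheets.

\begin{definition}
Let
$$
[\![f]\!]=\sup_{x\in\R^2,\ 0<\rho\leq1}\ \frac1\rho\int_{B_\rho(x)}\bigl(|f|+|f|^2\bigr).
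$$
The \emph{thickness} of $u$ on $(0,T)$ is
$$
\Theta_{\theta,M}(u,T)=\inf\ \operatorname*{ess\,sup}_{0<t<T}\ [\![u(t)-U_{z(t)}]\!],
$$
where the infimum is taken over all measurable maps $z:(0,T)\to\cC(\theta,M)$.
\end{definition}

If $u(t)$ is bounded and equals $U_z$ outside the $w$-neighbourhood of the curve, then $[\![u(t)-U_z]\!]\lesssim w$. If $u(t)$ is bounded and is induced by a vorticity obtained by moving each part of $z_\#d\alpha$ a distance at most $w$, then $|u(t)-U_z|\lesssim\min(1,w/\dist(x,z(\T)))$, so that $[\![u(t)-U_z]\!]\lesssim w\log(1/w)$. A lower bound on $\Theta$ therefore bounds both of these widths from below.

\subsection*{The main results}

Write $\hol(f)=\sup\{r:f\in C^r\}$ for the H\"older exponent of $f$. Throughout, $z_0$ is a regular sheet with strength $\gamma_0$, and
$$
u_0=U_{z_0},\qquad a=\hol(z_0)\in(1,\infty],\qquad g_\pm=\arg z_0'\pm\log\gamma_0 .
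$$
Note that $\min(\hol(g_+),\hol(g_-))=a-1$. The functions $g_\pm$ are the two halves of the data in Wu's theorems \cite{Wu02,Wu06}, and $g_+$ is the one that is unstable forward in time.

\begin{theorem}\label{t:upper}
Let $1<s<p<a$ and $0\leq c_0<\int_\T|z_0'|^2d\alpha$. There exist $T,\theta,M$ and sheets $z(t)\in\cC(\theta,M)$, smooth for $0<t\leq T$ and tending to $z_0$ as $t\to0$, with the following property. The Euler equations have infinitely many bounded weak solutions $u$ on $(0,T)$ with datum $u_0$ such that, for almost every $t$,
\begin{enumerate}
\item[(i)] $u(t)=U_{z(t)}$ outside the $t^s$-neighbourhood of $z(\T,t)$;
\item[(ii)] $\int_{\R^2}\bigl(|u(t)|^2-|u_0|^2\bigr)dx=-c_0t^p$.
\end{enumerate}
In particular $\Theta_{\theta,M}(u,t)\lesssim t^s$.
\end{theorem}

\begin{theorem}\label{t:lower}
Suppose that $a<\infty$ and $\hol(g_+)=a-1$. Let $s>a$, $0<\theta<1$ and $M\geq1$. Then there are arbitrarily small $T>0$ such that every weak solution of \eqref{NS} on $(0,T)$, with datum $u_0$ and any viscosity $0\leq\nu\leq T^s$, satisfies
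$$
\Theta_{\theta,M}(u,T)>T^s .
$$
\end{theorem}

Let $s_+$ be the supremum of those $s$ for which some weak Euler solution with datum $u_0$ has $\Theta_{\theta,M}(u,t)=O(t^s)$ for some $\theta,M$. Define $s_-$ in the same way for negative times. The symmetry $u(x,t)\mapsto-\overline{u(\bar x,-t)}$ replaces $z_0$ by $\bar z_0$ and $g_\pm$ by $-g_\mp$. The two theorems therefore give the following.

\begin{corollary}\label{c:main}
For every regular sheet, $\min(s_+,s_-)=a$. If $\hol(\arg z_0')\neq\hol(\gamma_0)$, then $s_+=s_-=a$.
\end{corollary}

The second statement covers, for example, a circle with a strength of finite smoothness, and a curve of finite smoothness with constant strength. Some hypothesis on $g_+$ is to be expected in Theorem \ref{t:lower}, since exact forward solutions with rough $g_-$ are constructed in \cite{DR,Wu06}.

Theorem \ref{t:lower} assumes no energy inequality and no bound on the vorticity. It applies to Delort's solutions and to all solutions obtained by convex integration. For $\nu\ll T^{2s-1}$ the bound exceeds the laminar width $\sqrt{\nu T}$. For non-vanishing strength, Theorem \ref{t:upper} improves on \cite{MS} both in the regularity of the data and in the width of the layer. We do not decide the endpoint $s=a$, and we do not claim that the solutions of Theorem \ref{t:upper} are inviscid limits or satisfy the local energy inequality.

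The exponent can be read off from a linear model. To leading order, a layer of width $w$ acts on the sheet as a variable surface tension $q=O(w)$; corrections to \eqref{BR} for thin layers go back to Moore \cite{Mo}. The unstable mode then obeys $\partial_ty=\Lambda y+\partial_\alpha q$, where $\Lambda=|\partial_\alpha|$. It stays bounded only if $y(0)=-\int_0^\infty e^{-t\Lambda}\partial_\alpha q\,dt$ up to a constant, and for $|q|\lesssim t^s$ this is a representation of a function with H\"older exponent at least $s$. Corollary \ref{c:main} is thus a nonlinear analogue of Dyn'kin's description of smoothness by pseudoanalytic extension \cite{Dy}.

In Section \ref{s:sub} we show that a sheet with small positive surface tension can be thickened into a subsolution. It is enough to solve the equation for the sheet to finite order in $t$, since the subsolution absorbs the error. This idea is due to F\"orster and Sz\'ekelyhidi \cite{FS} and was used for vortex sheets in \cite{MS}. Section \ref{s:B} collects estimates for $B$. In Section \ref{s:z} we construct the sheet and its tension. There we restore the integral compatibility conditions by a finite-dimensional correction of the curve, a device used by Noisette and Sz\'ekelyhidi \cite{NS}. Section \ref{s:lower} contains the proof of Theorem \ref{t:lower}.

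\subsection*{Notation}
We write $\|\cdot\|$ for the supremum norm in $\alpha$. We fix an even function $\chi\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$, and put $D=-i\partial_\alpha$ and $S_h=\chi(hD)$. The Hilbert transform $\cH$ is normalised by $\Lambda=\cH\partial_\alpha$, and $\partial_\alpha^{-1}$ denotes the primitive with mean zero. Estimates containing $\eps$ hold for every small $\eps>0$, with constants depending on $\eps$.

\section{Subsolutions in a thin layer}\label{s:sub}

We use the following criterion; see \cite{DS}, \cite[Theorem 1.3]{Sz} and, for the whole plane, \cite[Section 2]{MS}.

\begin{theorem}\label{t:hp}
Let $\cU\subset\R^2\times(0,T)$ be bounded and open. Let $v$ be a bounded divergence-free field with $v(t)\to u_0$ in $L^2_{loc}$ as $t\to0$. Let $R$ be a bounded symmetric tensor, positive definite in $\cU$ and zero elsewhere. Suppose that
$$
\partial_tv+\dv(v\otimes v+R)+\nabla P=0,
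$$
and that $v,R,P$ are continuous in $\cU$. Then the Euler equations have infinitely many bounded weak solutions $u$ with datum $u_0$ such that, almost everywhere, $u=v$ outside $\cU$ and $|u|^2=|v|^2+\operatorname{tr}R$.
\end{theorem}

Our sheets are smooth for $t>0$ and vary on the scale $t$. We call a smooth function $f$ on $\T\times(0,T]$ \emph{moderate} if there is a $K$ such that $|\partial^mf|\leq C_mt^{-K-|m|}$ for all derivatives in $(\alpha,t)$. We write $f\in\cO(b)$ if $f$ is moderate and $|f|\lesssim t^{b-\eps}$. Interpolation on squares of side $t/2$ shows that first derivatives map $\cO(b)$ into $\cO(b-1)$. Since $\|\cH f\|\lesssim\|f\|_{C^\eps}$, the Hilbert transform preserves $\cO(b)$. Interpolation in $\alpha$ shows that $f_\alpha\in\cO(\theta-1)$ if $f$ is moderate and bounded in $C^\theta(\T)$.

In Sections \ref{s:sub} and \ref{s:z} we fix $\theta\in(0,1)$ with $1+\theta<s<p$, and we decrease $T$ finitely many times without comment. A \emph{motion} is a moderate map $z$ such that all $z(t)$ lie in one class $\cC(\theta,M)$, $\partial_tz$ is bounded in $C^\theta(\T)$, and $z(t)\to z_0$ as $t\to0$. For a motion, $z_{\alpha\alpha}$ and $z_{\alpha t}$ belong to $\cO(\theta-1)$.

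\begin{proposition}\label{p:sub}
Let $z$ be a motion, and let $q$ be real with $q-t^p\in\cO(p')$ for some $p'>p$. Suppose that
\begin{equation}\label{e:res}
e:=\partial_tz-B[z]-i\partial_\alpha(qz_\alpha)
\end{equation}
satisfies
\begin{equation}\label{e:cond}
e\in\cO(2p),\qquad\int_\T e\,d\alpha=0,\qquad\int_\T e\cdot z\,d\alpha=0 .
\end{equation}
Then the conclusions of Theorem \ref{t:upper} hold with this $z$.
\end{proposition}

\begin{proof}
\emph{Step 1: the sheet.} Put $U=U_{z(t)}$, $\tau=z_\alpha/|z_\alpha|$ and $n=i\tau$. By the Plemelj--Privalov theorem \cite{Mu}, $U$ is bounded and uniformly H\"older continuous on each side of the curve. Its trace on the side of $\pm n$ is $B\mp\gamma\tau/2$. Integrating by parts on each side gives, for any regular sheet (cf.\ \cite{LNS}),
\begin{equation}\label{e:weak}
\int U\cdot\nabla^\perp\varphi\,dx=-\int_\T\varphi(z)\,d\alpha,\qquad
\int U\otimes U:\nabla\nabla^\perp\varphi\,dx=-\int_\T\nabla\varphi(z)\cdot B[z]\,d\alpha .
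\end{equation}
Hence there is a pressure $P$, smooth off the sheet, such that
$$
\partial_tU+\dv(U\otimes U)+\nabla P=z_\#\bigl(-i(z_t-B)\,d\alpha\bigr)=F_q+F_e,
$$
where $F_q=z_\#(\partial_\alpha(qz_\alpha)\,d\alpha)$ and $F_e=z_\#(-ie\,d\alpha)$.

Let $w=t^s$ and $X(\alpha,\xi,t)=z+\xi wn$ for $|\xi|<1$. Then $X_\alpha=j\tau$, where $j=|z_\alpha|+o(1)$ is affine in $\xi$. Since $w\|n_\alpha\|\to0$ and $z(t)\in\cC(\theta,M)$, the map $X(\cdot,t)$ is a diffeomorphism onto the $w$-neighbourhood $\Omega(t)$ of the curve. In these coordinates $\nabla=nw^{-1}\partial_\xi+\tau j^{-1}\partial_\alpha$. So for $f\in\cO(b)$ and smooth $G=G(\xi)$,
\begin{equation}\label{e:calc}
\begin{split}
\nabla(fG)&=w^{-1}fG'n+O(t^{b-1-\eps}),\\
\nabla^2(fG)&=w^{-2}fG''\,n\otimes n+O(w^{-1}t^{b-1-\eps}).
\end{split}
\end{equation}
Let $\cU$ be the space-time set where $0<|\xi|<1$. Call a distribution \emph{negligible} if it is the divergence of a symmetric tensor which vanishes outside $\cU$, is continuous in $\cU$, and is uniformly $o(t^{p-s})$ as $t\to0$. A bound $O(t^{p-1-\eps})$ suffices, because $s>1$.

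\emph{Step 2: the layer.} Fix an even $\Psi\in C_c^\infty(-1,1)$ with $\Psi(0)=1$ and $\int\Psi=0$. Set
$$
\psi_0=\tfrac12q|z_\alpha|^2,\qquad\psi=\psi_0\Psi(\xi),\qquad d=\nabla^\perp\psi,\qquad v=U+d,\qquad V=X_t\circ X^{-1}.
$$
Then
\begin{equation}\label{e:split}
\partial_tv+\dv(v\otimes v)+\nabla P=F_e+(F_q+\dv\Sigma_0)+F_d,
\end{equation}
where
$$
\Sigma_0=(U-V)\otimes d+d\otimes(U-V)+d\otimes d,\qquad F_d=\partial_td+\dv(V\otimes d+d\otimes V).
$$
We claim that the three terms on the right of \eqref{e:split} are negligible.

For the first two we use Airy stress functions. Let $A$ be smooth on each closed half of the layer and vanish near $|\xi|=1$. Let $\Sigma(A)=\nabla^\perp\otimes\nabla^\perp A$, computed separately in each half. This tensor is divergence-free in each half, and $\Sigma(A)n=(\tau\cdot\nabla)\nabla^\perp A$. Therefore
\begin{equation}\label{e:airy}
\dv\Sigma(A)=z_\#\bigl(\partial_\alpha[\nabla^\perp A]\,d\alpha\bigr),
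\end{equation}
where $[\cdot]$ is the trace from $\xi>0$ minus the trace from $\xi<0$.

By \eqref{e:cond}, the function $g=-\partial_\alpha^{-1}e$ is well defined and $\int g\cdot z_\alpha=0$. Take $A=0$ for $\xi<0$, and
$$
A=\bigl(\partial_\alpha^{-1}(g\cdot z_\alpha)+w\xi\,g\cdot n\bigr)\chi(4\xi)\quad\text{for }\xi>0 .
$$
Then $[\nabla A]=g$, so that $\dv\Sigma(A)=F_e$. By \eqref{e:calc}, $\Sigma(A)=O(t^{2p-2s-\eps})=o(t^{p-s})$. Thus $F_e$ is negligible.

Next, $V=z_t+o(1)=B+o(1)$ by \eqref{e:res}, and so $U-V=-\frac12\gamma\sgn(\xi)\tau+o(1)$ in the layer. Also $d=-w^{-1}\psi_0\Psi'\tau+o(t^{p-s})$ by \eqref{e:calc}. Hence
$$
\Sigma_0=w^{-1}\gamma\psi_0\sgn(\xi)\Psi'\,\tau\otimes\tau+o(t^{p-s}).
$$
Take $A=w\gamma\psi_0\int_0^{|\xi|}\Psi$, which vanishes near $|\xi|=1$. Then $[\nabla^\perp A]=-2\gamma\psi_0\tau=-qz_\alpha$, so that $\dv\Sigma(A)=-F_q$. By \eqref{e:calc}, $\Sigma_0-\Sigma(A)=o(t^{p-s})$. Thus $F_q+\dv\Sigma_0$ is negligible.

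For the third term, a direct computation gives
$$
(F_d)_k=\nabla_k^\perp(\psi_t+V\cdot\nabla\psi+\psi\dv V)-\partial_l(\psi\nabla_k^\perp V_l)+\nabla_l^\perp(\psi\,\partial_lV_k),
$$
and $\psi_t+V\cdot\nabla\psi=\Psi\,\partial_t\psi_0$. So $F_d=\dv\Sigma_1$, where the entries of $\Sigma_1$ are constant linear combinations of $\Psi\partial_t\psi_0$ and $\Psi\psi_0\partial_lV_k$. The Jacobian of $X$ is $wj$. By Cramer's rule, the entries of $wj\nabla V$ are, up to sign, of the form $\partial_\alpha V_k\,\partial_\xi X_l-\partial_\xi V_k\,\partial_\alpha X_l$. These are affine in $\xi$, with coefficients in $\cO(s-1)$. Consequently
$$
wj\,\Sigma_1=\Psi(\xi)(m_0+\xi m_1),\qquad m_0,m_1\in\cO(p+s-1).
$$
In particular $\Sigma_1=O(t^{p-1-\eps})$, which disposes of its symmetric part. The antisymmetric part contributes $\nabla^\perp f$, where $f$ is a scalar with $\int_{-1}^1wjf\,d\xi=0$, since $\int\Psi=\int\xi\Psi=0$. The field
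$$
\mathbf b=\frac{X_\xi}{wj}\int_{-1}^\xi wjf\,d\xi'
$$
is supported in the layer and satisfies $\dv\mathbf b=f$ and $\nabla\mathbf b=O(t^{p-1-\eps})$. The identity
$$
\nabla^\perp\dv\mathbf b=\dv\bigl(\nabla\mathbf b^\perp+(\nabla\mathbf b^\perp)^T-2(\dv\mathbf b^\perp)\mathrm{Id}\bigr)
$$
now shows that $F_d$ is negligible.

We have proved that the right side of \eqref{e:split} equals $\dv\widetilde R$, with $\widetilde R=o(t^{p-s})$ as in the definition of negligibility.

\emph{Step 3: the energy.} We have $\int(|U|^2-|u_0|^2)\,dx=2H[z(t)]-2H[z_0]$, where
$$
H[z]=-\frac1{4\pi}\iint\log|z(\alpha)-z(\beta)|\,d\alpha\,d\beta .
$$
By \eqref{e:res}, $B_\alpha\in\cO(\theta-1)$, and
$$
\frac{d}{dt}H[z]=\int z_t\cdot iB\,d\alpha=\int\bigl(e\cdot iB-qz_\alpha\cdot B_\alpha\bigr)d\alpha=O(t^{p+\theta-1-\eps}).
$$
Moreover $\int U\cdot d=-\int\psi_0\,d\alpha$ by \eqref{e:weak}, and $\int|d|^2=O(t^{2p-s})$. It follows that
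$$
\int\bigl(|u_0|^2-|v|^2\bigr)dx=\Bigl(\int|z_0'|^2d\alpha+o(1)\Bigr)t^p .
$$
Define $k(t)$ by
$$
2k(t)|\Omega(t)|=\int\bigl(|u_0|^2-|v|^2\bigr)dx-c_0t^p .
$$
Then $k(t)$ is positive and comparable to $t^{p-s}$. So the tensor
$$
R=k(t)\mathbf 1_{\cU}\,\mathrm{Id}-\widetilde R+\tfrac12(\operatorname{tr}\widetilde R)\mathrm{Id}
$$
is positive definite in $\cU$ for small $t$. Absorbing the multiples of the identity into the pressure, we can apply Theorem \ref{t:hp}. This gives (i), and (ii) follows from $\operatorname{tr}R=2k\mathbf 1_\cU$.
\end{proof}

\section{The operator $B$}\label{s:B}

\begin{lemma}\label{l:B}
Let $z\in\cC(\theta,M)$.
\begin{enumerate}
\item[(a)] If $z$ is bounded in $C^r$, $r>1$, then $B[z]$ is bounded in $C^\rho$ for every $\rho<r-1$.
\item[(b)] If $|\partial^jz_\alpha|\lesssim\ell^{-j}$ for all $j\leq m+1$, then $|\partial^mB[z]|\lesssim\ell^{-m-1}$. If $z$ depends on time, this also holds with $\partial$ denoting derivatives in $(\alpha,t)$. In particular $B[z]$ is moderate for every motion $z$.
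\end{enumerate}
\end{lemma}

\begin{proof}
We have
$$
\overline{B[z]}(\alpha)=\frac1{2\pi i}\int_{-\pi}^\pi\bigl(G(\alpha,h)-G(\alpha,0)\bigr)\frac{dh}h,\qquad
\frac1{G(\alpha,h)}=\int_0^1z_\alpha(\alpha-\sigma h)\,d\sigma,
$$
and $|G|\leq M$. In case (a) the difference in the integrand is $O(|h|^\theta)$ and is bounded in $C^{r-1}$. By interpolation its $C^\rho$ norm is bounded by a positive power of $|h|$. In case (b) its derivatives of order $m$ are $O(|h|\ell^{-m-1})$. For a motion $z_\alpha\in\cO(0)$, so we may take $\ell=t^{1+1/(m+1)}$.
\end{proof}

The linearisation of $B$ is given by
$$
\overline{B'[z]y}(\alpha)=\frac i{2\pi}\,\mathrm{p.v.}\!\int_\T\frac{y(\alpha)-y(\beta)}{(z(\alpha)-z(\beta))^2}\,d\beta .
$$
If the segment from $z$ to $z+y$ lies in one class $\cC(\theta,M)$, then $B[z+y]-B[z]=\int_0^1B'[z+\sigma y]y\,d\sigma$. For $b\in\C\setminus\{0\}$ define the real-linear map $\cA(b)y=-i\bar y/(2\bar b^2)$. It is symmetric, and
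\begin{equation}\label{e:eig}
\cA(b)\bigl(be^{\mp i\pi/4}\bigr)=\pm\frac1{2|b|^2}\,be^{\mp i\pi/4}.
\end{equation}

\begin{lemma}\label{l:lin}
For $z\in\cC(\theta,M)$ we have $\int\zeta\cdot B'[z]y=\int y\cdot B'[z]\zeta$ and
\begin{equation}\label{e:lin}
\|B'[z]y-\cA(z_\alpha)\Lambda y\|_{L^m}\lesssim\|y\|_{L^m}^\theta\|y_\alpha\|_{L^m}^{1-\theta},\qquad m\in\{1,\infty\}.
\end{equation}
In particular $\|B'[z]y\|\lesssim\|y\|_{C^{1+\eps}}$.
\end{lemma}

\begin{proof}
Symmetry follows by exchanging $\alpha$ and $\beta$. Recall that
$$
\Lambda y(\alpha)=\frac1\pi\,\mathrm{p.v.}\!\int_{-\pi}^\pi\frac{y(\alpha)-y(\alpha-h)}{4\sin^2(h/2)}\,dh .
$$
The kernels $(z(\alpha)-z(\alpha-h))^{-2}$ and $(2z_\alpha(\alpha)\sin(h/2))^{-2}$ differ by $O(|h|^{\theta-2})$. So the left side of \eqref{e:lin} is at most
$$
C\int\min\bigl(\|y\|_{L^m},|h|\,\|y_\alpha\|_{L^m}\bigr)|h|^{\theta-2}dh ,
$$
which gives the claim.
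\end{proof}

The same computation estimates the remainder in the product rule:
\begin{equation}\label{e:prod}
\|\Lambda(gf)-g\Lambda f-f\Lambda g\|\lesssim\|g\|_{C^\theta}\|f\|^\theta\|f_\alpha\|^{1-\theta}.
\end{equation}

\section{Construction of the curve and its tension}\label{s:z}

Theorem \ref{t:upper} follows from Proposition \ref{p:sub} and the next result.

\begin{proposition}\label{p:z}
If $p<a$, there exist $z$ and $q$ satisfying the hypotheses of Proposition \ref{p:sub}.
\end{proposition}

\begin{proof}
We use only that $z_0\in C^r$ for all $r<a$, so we may take $a$ finite.

Say that $f$ has \emph{high frequency} if its Fourier coefficients vanish for $|k|<1/t$. This property passes to $\partial_tf$. If $f\in\cO(b)$ has high frequency, then $\partial_\alpha^{-1}f$ and $\Lambda^{-1}f$ belong to $\cO(b+1)$, by Bernstein's inequalities. For $f\in\cO(b)$ with $b\geq0$ put
$$
\cI f=S_t\int_0^tf\,dt',\qquad\cK f=\Lambda^{-1}\Bigl((1-S_t)f-(\partial_tS_t)\int_0^tf\,dt'\Bigr).
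$$
Then $\cI f,\cK f\in\cO(b+1)$, the function $\cK f$ has high frequency, and
\begin{equation}\label{e:IK}
f=\partial_t\cI f+\Lambda\cK f .
\end{equation}

\emph{Step 1: a first approximation.} Let $z^0=S_tz_0$ and $z^{n+1}=S_tz_0+\cI B[z^n]$. We claim that each $z^n$ is a motion and is bounded in $C^r$ for all $r<a$. This is clear for $n=0$. If it holds for $z^n$, then by Lemma \ref{l:B} the function $B[z^n]$ is moderate and bounded in $C^{r-1}$ for all $r<a$. Since $\|S_tf\|_{C^r}\lesssim t^{-1}\|f\|_{C^{r-1}}$, the map $z^{n+1}$ is bounded in $C^r$. It therefore tends to $z_0$ in $C^1$. Furthermore,
\begin{equation}\label{e:first}
\partial_tz^{n+1}-B[z^n]=(\partial_tS_t)\Bigl(z_0+\int_0^tB[z^n]\,dt'\Bigr)-(1-S_t)B[z^n].
\end{equation}
The symbol of $t\partial_tS_t$ is supported in $1\leq t|k|\leq2$. Hence \eqref{e:first} belongs to $\cO(a-1)$ and is bounded in $C^\theta$. This proves the claim.

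We have $z^1-z^0\in\cO(b_0)$ with $b_0=1$. Suppose that $z^{n+1}-z^n\in\cO(b_n)$. Interpolating with the $C^r$ bounds and using Lemma \ref{l:lin}, we get $B[z^{n+1}]-B[z^n]\in\cO(b_n(1-1/a))$. So we can take $b_{n+1}=1+b_n(1-1/a)$, and this sequence increases to $a$. By \eqref{e:first},
$$
\partial_tz^{n+1}-B[z^{n+1}]\in\cO(b_{n+1}-1).
$$
Take $z=z^{n+1}$ with $n$ large, and $q=t^p$. Since $qz_{\alpha\alpha}\in\cO(p-1+\theta)$, the residual \eqref{e:res} belongs to $\cO(b)$ for some $b>p-1$.

\emph{Step 2: improving the residual.} Suppose that $z$ is a motion, $q\in\cO(p)$, and $e\in\cO(b)$ with $b>p-1>\theta$. Write $e=-z_\alpha(e_1+ie_2)$ with $e_1,e_2$ real. We replace $(z,q)$ by $(z+y,q+\tilde q)$, where $y=z_\alpha(y_1+iy_2)$ and $y_1,y_2,\tilde q\in\cO(b+1)$ are real. Then $z+y$ is again a motion.

Put $c=1/(2|z_\alpha|^2)$, and let $\equiv$ denote equality modulo $\cO(b+\theta)$. By \eqref{e:prod}, $\Lambda(gf)\equiv g\Lambda f$ if $f\in\cO(b+1)$ and $g$ is a smooth function of $z_\alpha$. Using this, \eqref{e:lin}, and the inequalities $2b>b+\theta$ and $p-1>\theta$, we find
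\begin{gather*}
\partial_ty\equiv z_\alpha\partial_t(y_1+iy_2),\\
B[z+y]-B[z]\equiv\cA(z_\alpha)\Lambda y\equiv-cz_\alpha(\Lambda y_2+i\Lambda y_1),\\
\partial_\alpha\bigl((q+\tilde q)(z+y)_\alpha-qz_\alpha\bigr)\equiv z_\alpha\partial_\alpha\tilde q .
\end{gather*}
So the new residual lies in $\cO(b+\theta)$, provided that
\begin{equation}\label{e:sys}
\partial_ty_1+c\Lambda y_2\equiv e_1,\qquad\partial_ty_2+c\Lambda y_1-\partial_\alpha\tilde q\equiv e_2 .
\end{equation}
Without $\tilde q$ this would be the Cauchy problem for an elliptic system. With $\tilde q$ it has an explicit solution. Let $f=e_1-c\Lambda\cI e_2\in\cO(b)$, and set
$$
y_1=\cI f,\qquad y_2=\cI e_2+c^{-1}\cK f,\qquad
\tilde q=c\cH y_1-\cH\cK e_2+c^{-1}\partial_\alpha^{-1}\partial_t\cK f .
$$
All three belong to $\cO(b+1)$. Derivatives falling on $c^{\pm1}$ produce terms in $\cO(b+\theta)$. Both relations in \eqref{e:sys} therefore follow from \eqref{e:IK}.

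After finitely many such corrections we have $e\in\cO(2p)$. Each correction of $q$ lies in some $\cO(b+1)$ with $b+1>p$, so $q-t^p\in\cO(p')$ for some $p'>p$.

\emph{Step 3: the compatibility conditions.} Exchanging $\alpha$ and $\beta$ shows that $\int B[z]=0$ and $\int z\cdot B[z]=0$. Also $\int z\cdot i\partial_\alpha(qz_\alpha)=0$. Hence, for every pair $(z,q)$,
$$
\frac d{dt}\int z\,d\alpha=\int e\,d\alpha,\qquad\frac d{dt}\int|z|^2d\alpha=2\int e\cdot z\,d\alpha .
$$
So the mean and the variance of $z(t)$ differ from those of $z_0$ by elements of $\cO(2p+1)$. We translate and dilate $z(t)$ so that they agree exactly. This changes $z$ by an element of $\cO(2p+1)$ and $e$ by an element of $\cO(2p)$. The two displayed identities now give \eqref{e:cond}.
\end{proof}

\section{The lower bound}\label{s:lower}

We prove Theorem \ref{t:lower} by contradiction. We first show that a thin solution must follow an approximate solution of \eqref{BR} with smoothed data. We then test against the unstable mode and find that $g_+$ is smoother than assumed.

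Decreasing $\theta$ and increasing $M$, we may suppose that $1+\theta<a$ and $z_0\in\cC(\theta,M)$. Fix
$$
\kappa=\theta^2/40,\qquad J=\lceil2a/\kappa\rceil,\qquad\max(1+\theta,a-\kappa)<r<a,
$$
and a small $\eta>0$ depending on $\theta,a,r,s$. For a large dyadic number $\lambda_*$ define $\ell$, $T_j$ and $L$ by
$$
T_j=\ell^{1+(j+1)\eta},\qquad\lambda_*=1/T_{J+1},\qquad L=\log(1/\ell).
$$
All constants below are independent of $\ell$. If the theorem fails, then for every small $\ell$ there are a viscosity $\nu\leq\ell^s$, a weak solution $u$ on $(0,T_0)$, and sheets $z(t)\in\cC(\theta,M)$ such that
\begin{equation}\label{e:thin}
[\![u(t)-U_{z(t)}]\!]\leq\ell^s\quad\text{for almost every }t<T_0 .
\end{equation}
Put $z(0)=z_0$ and $\mathsf f=|u-U_z|+|u-U_z|^2$. For a test function $\varphi$ let
$$
\cN(z)=\int_\T\bigl(\varphi_t(z)+\nabla\varphi(z)\cdot B[z]\bigr)d\alpha .
$$
We insert $u=U_z+(u-U_z)$ into the weak formulation and use \eqref{e:weak}. For every interval $I$ with endpoints outside a fixed null set, which does not contain $0$, this gives
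\begin{equation}\label{e:master}
\begin{split}
\Bigl|\Bigl[\int\varphi(z)\,d\alpha\Bigr]_{\partial I}-\int_I\cN(z)\,dt\Bigr|
\lesssim{}&\sum_{t\in\partial I}\int|\nabla\varphi|\,\mathsf f\,dx+\nu\int_I\!\int|\nabla^2\varphi(z)|\,d\alpha\,dt\\
&+\int_I\!\int\bigl(|\nabla\varphi_t|+|\nabla^2\varphi|+\nu|\nabla^3\varphi|\bigr)\mathsf f\,dx\,dt .
\end{split}
\end{equation}
From now on we consider only times outside this null set at which \eqref{e:thin} holds. The quantities in \eqref{e:master} do not change when $z(\alpha,t)$ is relabelled as $z(\pm\alpha+\alpha_1,t)$, with a sign and a shift depending on $t$.

\begin{lemma}\label{l:label}
After relabelling, $\|z(t)-z_0\|\lesssim\ell^{1/6}$.
\end{lemma}

\begin{proof}
Let $\rho=\ell^{1/6}$. By \eqref{e:master}, $|\int(\varphi(z)-\varphi(z_0))\,d\alpha|\lesssim\ell\|\varphi\|_{C^3}$ for time-independent $\varphi$ supported in a fixed ball. Mollifying at scale $\rho^2$, we bound the same integral by $C\rho^2\operatorname{Lip}\varphi$ for every Lipschitz $\varphi$.

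The choice $\varphi=\dist(\cdot,z_0(\T))$ shows that every point $z(\alpha)$ lies within $C\rho$ of $z_0(\T)$. Extend $z_0(\alpha)\mapsto e^{i\alpha}$ to a Lipschitz map $\Pi$ on the plane. Then $F=\arg\Pi(z)$ is a Lipschitz map of $\T$ with $|z-z_0\circ F|\lesssim\rho$. In particular $F(\alpha)=F(\beta)$ implies $|\alpha-\beta|\lesssim\rho$.

For an arc $A$, the choice $\varphi=(1-\rho^{-1}\dist(\cdot,z(A)))_+$ gives $|A|\leq|F(A)|+C\rho$. The same holds for the complementary arc, and the two images overlap in a set of measure $O(\rho)$. Hence $|F(A)|=|A|+O(\rho)$.

Now lift $F$ to $\R$ and let $|A|\leq\pi$. Applying the last relation also to the subarc between a maximum and a minimum point of $F$ on $A$, we see that these points lie within $C\rho$ of the endpoints. Thus $|F(\beta)-F(\alpha)|=|\beta-\alpha|+O(\rho)$ for $|\beta-\alpha|\leq\pi$. By continuity the sign of $F(\beta)-F(\alpha)$ is constant for $C\rho\leq\beta-\alpha\leq\pi$. So $F(\alpha)=\pm\alpha+\alpha_1+O(\rho)$.
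\end{proof}

\begin{lemma}\label{l:ref}
There is a smooth map $Z$ on $\T\times[0,T_0]$, with $Z(0)=S_\ell z_0$ and with values in a fixed class $\cC(\theta,M')$, such that
\begin{gather*}
\|Z-z_0\|\lesssim\ell,\qquad\|Z_\alpha-z_0'\|\lesssim\ell^\theta,\qquad\|Z_t\|\lesssim1,\qquad\|Z_t-B[Z]\|\lesssim\ell^s,\\
\|\partial_\alpha^jZ_\alpha\|+\|\partial_\alpha^jZ_t\|\lesssim\ell^{\theta-j}\quad(j\geq1).
\end{gather*}
\end{lemma}

\begin{proof}
Let $Z^0=S_\ell z_0$ and $Z^{n+1}=Z^0+\int_0^tB[Z^n]\,dt'$. Suppose that $Z^n$ lies in a fixed class, and that $\|Z^n\|_{C^\rho}\lesssim1+\ell^{r'-\rho}$ for all $\rho\geq0$ and all $r'<a$. Interpolation between the two parts of Lemma \ref{l:B} gives $\|B[Z^n]\|_{C^\rho}\lesssim1+\ell^{r'-1-\rho}$ for all such $\rho$ and $r'$. Hence $\|Z^{n+1}-Z^0\|_{C^\rho}\lesssim\ell+\ell^{r'-\rho}$. By induction, each $Z^n$ has all the stated properties except the bound on $Z_t-B[Z]$.

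If $\|Z^{n+1}-Z^n\|\lesssim\ell^b$, then interpolation with a high norm and Lemma \ref{l:lin} give $\|B[Z^{n+1}]-B[Z^n]\|\lesssim\ell^{b-1-\eta/2}$. Since $T_0=\ell^{1+\eta}$, it follows that $\|Z^{n+2}-Z^{n+1}\|\lesssim\ell^{b+\eta/2}$. We can therefore take $Z=Z^n$ with $n$ large, independently of $\ell$.
\end{proof}

Put $y=z-Z$. Fix a trigonometric polynomial $\Xi$ with $\int\Xi\cdot z_0'=1$. The derivative of $\alpha_1\mapsto\int\Xi\cdot z(\cdot+\alpha_1,t)$ is close to $1$ for small $\alpha_1$. After a further shift of size $O(\ell^{1/6})$ we may thus assume that
\begin{equation}\label{e:gauge}
\int_\T\Xi\cdot y\,d\alpha=0,\qquad\|y\|\lesssim\ell^{1/6}.
\end{equation}
No shift is needed at $t=0$, where $y(0)=(1-S_\ell)z_0$.

We next extend test fields from the curve $Z$ to the plane. Fix $\lambda\geq1$ and $\alpha_0\in\T$, and write
\begin{gather*}
\mu=\lambda+\ell^{-1},\qquad\mu_0=\lambda+\ell^{\theta-1},\\
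Q(\alpha)=1+\frac\lambda{(1+\lambda|\alpha-\alpha_0|)^2},\qquad W(x,t)=\frac1{\lambda^{-1}+|x-Z(\alpha_0,t)|}.
\end{gather*}

\begin{lemma}\label{l:ext}
Let $\tilde\zeta$ be smooth on $\T\times I$, with $\int\tilde\zeta\cdot Z_\alpha\,d\alpha=0$ and
\begin{equation}\label{e:zeta}
|\partial_\alpha^j\tilde\zeta|+\lambda^{-1}|\partial_\alpha^j\partial_t\tilde\zeta|\lesssim\lambda^jE(t)Q(\alpha)\qquad(j\leq2)
\end{equation}
for some function $E>0$. Then there is a smooth $\varphi$, supported in a fixed ball, such that $\nabla\varphi(Z,t)=\tilde\zeta$ and
\begin{equation}\label{e:phi}
|\nabla\varphi|\lesssim EW,\qquad|\nabla^2\varphi|+|\nabla\varphi_t|\lesssim\mu_0EW,\qquad|\nabla^3\varphi|+|\nabla^2\varphi_t|\lesssim\mu^2EW .
\end{equation}
Moreover, if $\lambda|x-Z(\alpha,t)|$ is small, then
\begin{equation}\label{e:phih}
|\nabla\varphi(x,t)-\tilde\zeta(\alpha,t)|\lesssim(\lambda|x-Z(\alpha,t)|)^\theta EQ(\alpha).
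\end{equation}
\end{lemma}

\begin{proof}
For functions $f,g$ on $\T$ let $\mathcal E(f,g)(\alpha,h)=S_h(f+hg)$. Its first derivatives in $(\alpha,h)$ equal $(f_\alpha,g)$ at $h=0$. For general $h$ they are sums of terms $m(hD)f_\alpha$ and $m(hD)g$ with $m\in C_c^\infty(\R)$. Each further derivative in $\alpha$ or $h$ puts one more derivative on $f_\alpha$ and $g$, and changes $m$. The kernel of $m(hD)$ is $O(|h|^{-1}(1+|\alpha|/|h|)^{-4})$.

Let $X=\mathcal E(Z,iZ_\alpha)$. Its differential is $dX=(Z_\alpha,iZ_\alpha)+O(|h|^\theta)$. So $X$ is uniformly bi-Lipschitz for $|h|<h_0$, with $h_0$ independent of $\ell$. By Lemma \ref{l:ref}, $X_t$ is bounded, the first derivatives of $dX$ in $(\alpha,h,t)$ are $O(\ell^{\theta-1})$, and their derivatives in $(\alpha,h)$ are $O(\ell^{\theta-2})$. Define
$$
\varphi\circ X=\chi(4h/h_0)\,\mathcal E(f,g),\qquad f=\partial_\alpha^{-1}(\tilde\zeta\cdot Z_\alpha),\qquad g=\tilde\zeta\cdot iZ_\alpha,
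$$
and let $\varphi=0$ elsewhere. Then $\nabla\varphi(Z,t)=\tilde\zeta$.

The functions $f_\alpha$ and $g$ are $O(EQ)$. Their first derivatives in $(\alpha,t)$ are $O(\mu_0EQ)$, and the $\alpha$-derivatives of these are $O(\mu^2EQ)$. The convolution of $Q$ with the kernel above is at most
$$
C(\lambda^{-1}+|h|+|\alpha-\alpha_0|)^{-1}\lesssim W\circ X .
$$
The chain rule now gives \eqref{e:phi}. Terms in which the cut-off is differentiated are covered, because $\|f\|\lesssim E$, $\|f_t\|\lesssim\mu_0E$ and $W\gtrsim1$.

Finally, for $F\in\{f_\alpha,g\}$ we have
$$
|F(\beta)-F(\alpha)|\lesssim EQ(\alpha)(\lambda|\beta-\alpha|)^\theta(1+\lambda|\beta-\alpha|)^2 .
$$
Integrating this against the kernel, and using that $dX$ is uniformly $C^\theta$, we obtain \eqref{e:phih}.
\end{proof}

Our test fields are solutions of the adjoint linear equation with frozen coefficients. Let $\Delta_1=S_1$, and $\Delta_\lambda=S_{1/\lambda}-S_{2/\lambda}$ for dyadic $\lambda\geq2$. Let $K_\lambda$ be the kernel of $\Delta_\lambda$. Put
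$$
\mathbf v_\pm(\alpha_0)=e^{\mp i\pi/4}\frac{z_0'(\alpha_0)}{|z_0'(\alpha_0)|},\qquad c=\frac1{2|z_0'(\alpha_0)|^2},\qquad\cA_0=\cA(z_0'(\alpha_0)),
$$
and, for a given time $t_0$,
$$
\zeta(\alpha,t)=\mathbf v_\pm(\alpha_0)\,\bigl(e^{\pm c(t_0-t)\Lambda}K_\lambda\bigr)(\alpha-\alpha_0).
$$
By \eqref{e:eig},
\begin{equation}\label{e:adj}
\partial_t\zeta+\cA_0\Lambda\zeta=0,\qquad\int\zeta(t_0)\cdot y(t_0)\,d\alpha=\mathbf v_\pm(\alpha_0)\cdot\Delta_\lambda y(\alpha_0,t_0).
\end{equation}
We use $\zeta$ in two cases:
\begin{enumerate}
\item[(A)] $I=[0,t_0]$, and either the sign is $-$ or $\lambda t_0\leq1$;
\item[(B)] $I=[t_0,t_1]$, the sign is $+$, and $\lambda\geq2$.
\end{enumerate}
For $\lambda\geq2$ the symbol of $\zeta$ is smooth and supported in $\lambda/2\leq|k|\leq2\lambda$. For $\lambda=1$ it is supported in $|k|\leq1$. So in both cases
\begin{equation}\label{e:kernel}
|\partial_\alpha^j\zeta|+\lambda^{-1}|\partial_\alpha^j\Lambda\zeta|\lesssim\frac{\lambda^{j+1}E(t)}{(1+\lambda|\alpha-\alpha_0|)^2},\qquad E(t)=e^{-c_1\lambda|t-t_0|},
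\end{equation}
with a fixed $c_1>0$. Since $|I|\leq\ell$, we have $\int_I\mu E\,dt\lesssim1$.

\begin{proposition}\label{p:dual}
Let $Y=\ell^b$ with $1/6\leq b\leq a$. Suppose that $\|y\|\lesssim Y$ on $I$ and that $\lambda\leq Y^{\theta/3-1}$. Then
$$
\Bigl|\Bigl[\int_\T\zeta\cdot y\,d\alpha\Bigr]_{\partial I}\Bigr|\lesssim L\,(\ell^s+\ell^\kappa Y).
$$
\end{proposition}

\begin{proof}
Let $\tilde\zeta=\zeta-k(t)\Xi$, where $k=\int\zeta\cdot Z_\alpha/\int\Xi\cdot Z_\alpha$. Then $|k|\lesssim E$. Integrating by parts in the terms that contain $Z_{\alpha t}$, we also get $|k'|\lesssim\lambda E$. So $\tilde\zeta$ satisfies the hypotheses of Lemma \ref{l:ext}. Let $\varphi$ be its extension. By \eqref{e:gauge}, $\tilde\zeta$ and $\zeta$ have the same integral against $y$, and so do their time derivatives.

Interpolation with the $C^{1+\theta}$ bound gives $\|y\|_{C^{1+\theta/3}}\lesssim Y^{\theta/3}\leq\ell^{\theta/18}\leq\ell^{2\kappa}$. Hence the curves $z^\sigma=Z+\sigma y$, $0\leq\sigma\leq1$, lie in a fixed class. By Lemmas \ref{l:lin} and \ref{l:ref},
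\begin{equation}\label{e:small}
\|B'[z^\sigma]y\|+\|B[z^\sigma]-Z_t\|+\|z^\sigma_\alpha-z_0'\|\lesssim\ell^\kappa .
\end{equation}
Summing over dyadic annuli and using \eqref{e:thin}, we also have
$$
\int_\T W(z^\sigma)\,d\alpha\lesssim L,\qquad\int_{\operatorname{supp}\varphi}W\mathsf f\,dx\lesssim L\ell^s .
$$
Since $\nu\mu\lesssim1$, it follows from \eqref{e:phi} that the right side of \eqref{e:master} is $O(L\ell^s)$. For the reference curve,
$$
\frac d{dt}\int\varphi(Z)\,d\alpha=\cN(Z)+\int\tilde\zeta\cdot(Z_t-B[Z])\,d\alpha=\cN(Z)+O(E\ell^s).
$$
By \eqref{e:phih}, and because $(\lambda Y)^\theta\leq Y^{\theta^2/3}\leq\ell^\kappa$,
$$
\int\bigl(\varphi(z)-\varphi(Z)\bigr)d\alpha=\int\zeta\cdot y\,d\alpha+O(\ell^\kappa Y).
$$
It therefore remains to show that $\cN(z)-\cN(Z)=O(\mathcal R)$, where $\mathcal R=\mu EL\ell^\kappa Y$.

We have $\frac d{d\sigma}\cN(z^\sigma)=\cN_1+\cN_2+\cN_3$, with
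\begin{gather*}
\cN_1=\int\bigl(\nabla\varphi_t(z^\sigma)+\nabla^2\varphi(z^\sigma)B[z^\sigma]\bigr)\cdot y\,d\alpha,\\
\cN_2=\int\bigl(\nabla\varphi(z^\sigma)-\tilde\zeta\bigr)\cdot B'[z^\sigma]y\,d\alpha,\qquad\cN_3=\int y\cdot B'[z^\sigma]\tilde\zeta\,d\alpha .
\end{gather*}
In $\cN_3$ we have used the symmetry of $B'$. By \eqref{e:phi} and \eqref{e:small}, $\cN_2=O(\mathcal R)$.

By \eqref{e:small}, $|z^\sigma_\alpha(\alpha)-z_0'(\alpha_0)|\lesssim\ell^\kappa+|\alpha-\alpha_0|^\theta$. So \eqref{e:lin} and \eqref{e:kernel} give
$$
\|B'[z^\sigma]\tilde\zeta-\cA_0\Lambda\zeta\|_{L^1}\lesssim E(\lambda^{1-\theta}+\lambda\ell^\kappa+1)\lesssim\mu E\ell^\kappa .
$$
Thus $\cN_3=\int y\cdot\cA_0\Lambda\zeta+O(\mathcal R)$.

We claim that $\cN_1=\int y\cdot\partial_t\tilde\zeta+O(\mathcal R)$. If $\lambda\leq\ell^{\kappa-1}$, then $\mu_0\lesssim\ell^\kappa\mu$, and both integrals are $O(\mathcal R)$. If $\lambda>\ell^{\kappa-1}$, then
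$$
\mu Y\lesssim\ell^{-\kappa}\lambda Y\leq\ell^{-\kappa}Y^{\theta/3}\leq\ell^\kappa .
$$
In this case we use $\partial_t\tilde\zeta=\nabla\varphi_t(Z)+\nabla^2\varphi(Z)Z_t$. By \eqref{e:phi} and \eqref{e:small}, the difference of the two integrals is at most $CEL(\mu^2Y+\mu\ell^\kappa)Y\lesssim\mathcal R$. This proves the claim.

The main terms of $\cN_1$ and $\cN_3$ cancel by \eqref{e:gauge} and \eqref{e:adj}, and the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:lower}]
\emph{Step 1: the solution follows $Z$.} Suppose that $\|y\|\lesssim Y=\ell^b$ on $[0,T_j]$, with $1/6\leq b\leq r$. Let $t_0\leq T_{j+1}$ and $\lambda\leq Y^{\theta/3-1}$. For the sign $-$, and for the sign $+$ when $\lambda\leq1/T_{j+1}$, we apply Proposition \ref{p:dual} in case (A). The term at $t=0$ is bounded by $C\|y(0)\|\lesssim\ell^{r'}$ for every $r'<a$. For the sign $+$ and $\lambda>1/T_{j+1}$ we use case (B) with $t_1\in(T_j/2,T_j)$. The term at $t_1$ is then smaller than any power of $\ell$, since $E(t_1)\leq\exp(-c_1\ell^{-\eta}/4)$.

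The vectors $\mathbf v_\pm(\alpha_0)$ are orthonormal, and $\alpha_0$ is arbitrary. Hence
$$
\|\Delta_\lambda y(t_0)\|\lesssim L(\ell^{r'}+\ell^\kappa Y).
$$
There are $O(L)$ such frequencies $\lambda$. By the $C^{1+\theta}$ bound, the remaining frequencies contribute at most $CY^{(1-\theta/3)(1+\theta)}\lesssim\ell^\kappa Y$. Taking $r'>r$, we conclude that
$$
\|y\|\lesssim\ell^{\min(r,\,b+\kappa/2)}\quad\text{on }[0,T_{j+1}].
$$
Starting from \eqref{e:gauge} and repeating this $J$ times, we get $\|y\|\lesssim\ell^r$ on $[0,T_J]$.

\emph{Step 2: the unstable component of the data.} We apply Proposition \ref{p:dual} once more, in case (B), with $Y=\ell^r$, $\lambda=\lambda_*$, $t_0=0$ and $t_1\in(T_J/2,T_J)$. This is allowed for small $\eta$, since $r(1-\theta/3)>1$. The term at $t_1$ is again smaller than any power of $\ell$. As $\lambda_*\ell\to\infty$, we have $\Delta_{\lambda_*}S_\ell=0$, so that $\Delta_{\lambda_*}y(0)=\Delta_{\lambda_*}z_0$. Therefore
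$$
\|\mathbf v_+\cdot\Delta_{\lambda_*}z_0\|\lesssim L(\ell^s+\ell^{r+\kappa}).
$$
Put $f=z_0'$. Then $\Delta_{\lambda_*}f$ is the convolution of $\Delta_{\lambda_*}z_0$ with the kernel of $\partial_\alpha S_{1/(2\lambda_*)}$. Since $\mathbf v_+\in C^\theta$ and $\|\Delta_{\lambda_*}z_0\|\lesssim\lambda_*^{-r}$, it follows that
\begin{equation}\label{e:unst}
\|\mathbf v_+\cdot\Delta_{\lambda_*}f\|\lesssim\lambda_*L(\ell^s+\ell^{r+\kappa})+\ell^{r-1+\theta}.
\end{equation}

\emph{Step 3: conclusion.} We pass to $g_+$ by an elementary form of Bony's paralinearisation \cite{Bo}. We have $g_+=G(f)$, where $G(f)=\arg f-\log|f|$ and
$$
dG(f)h=-\sqrt2\,|f|^{-1}\,\mathbf v_+\cdot h .
$$
Here we take continuous branches on $\R$. They are periodic up to a linear function, which $\Delta_{\lambda_*}$ annihilates. By Taylor's formula,
$$
G(f)=G(S_\ell f)+dG(S_\ell f)(1-S_\ell)f+O(\ell^{2(r-1)}).
$$
The first term contributes $O((\lambda_*\ell)^{-N})$ to $\Delta_{\lambda_*}g_+$, for every $N$. In the second term we replace $dG(S_\ell f)(\alpha)$ by $dG(f)(\alpha_0)$, with an error $O(\ell^\theta+|\alpha-\alpha_0|^\theta)$. Since $r-1>\theta$, this gives
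$$
\Delta_{\lambda_*}g_+=dG(f)\,\Delta_{\lambda_*}f+O(\ell^{r-1+\theta}).
$$
So $\|\Delta_{\lambda_*}g_+\|$ obeys the bound in \eqref{e:unst}.

The exponents $s$, $r+\kappa$ and $r+\theta$ all exceed $a$, and $\lambda_*=\ell^{-1-(J+2)\eta}$ with $J$ independent of $\eta$. For small $\eta$ there is therefore an $\eps_0>0$ such that $\|\Delta_{\lambda_*}g_+\|\lesssim\lambda_*^{1-a-\eps_0}$ for all large dyadic $\lambda_*$. This means that $\hol(g_+)>a-1$, contrary to the hypothesis.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ar} V.~Armegioiu, \emph{A converse to the relative energy inequality for incompressible Euler flows}, arXiv:2612.45491.

\bibitem{Bo} J.-M.~Bony, \emph{Calcul symbolique et propagation des singularit\'es pour les \'equations aux d\'eriv\'ees partielles non lin\'eaires}, Ann. Sci. \'Ecole Norm. Sup. 14 (1981).

\bibitem{CO} R.~Caflisch and O.~Orellana, \emph{Singular solutions and ill-posedness for the evolution of vortex sheets}, SIAM J. Math. Anal. 20 (1989).

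\bibitem{CCF} \'A.~Castro, D.~C\'ordoba and D.~Faraco, \emph{Mixing solutions for the Muskat problem}, Invent. Math. 226 (2021).

\bibitem{CZZ} A.~Cheskidov, Z.~Zeng and D.~Zhang, \emph{Admissible solutions of the Euler equations}, arXiv:2610.22491.

\bibitem{DS} C.~De Lellis and L.~Sz\'ekelyhidi Jr., \emph{On admissibility criteria for weak solutions of the Euler equations}, Arch. Ration. Mech. Anal. 195 (2010).

\bibitem{De} J.-M.~Delort, \emph{Existence de nappes de tourbillon en dimension deux}, J. Amer. Math. Soc. 4 (1991).

\bibitem{DR} J.~Duchon and R.~Robert, \emph{Global vortex sheet solutions of Euler equations in the plane}, J. Differential Equations 73 (1988).

\bibitem{Dy} E.~Dyn'kin, \emph{The pseudoanalytic extension}, J. Anal. Math. 60 (1993).

\bibitem{FS} C.~F\"orster and L.~Sz\'ekelyhidi Jr., \emph{Piecewise constant subsolutions for the Muskat problem}, Comm. Math. Phys. 363 (2018).

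\bibitem{Adm} \emph{Global existence of admissible weak solutions for the incompressible Euler equations}, preprint, arXiv:2612.15427.

\bibitem{KL} V.~Kamotski and G.~Lebeau, \emph{On 2D Rayleigh--Taylor instabilities}, Asymptot. Anal. 42 (2005).

\bibitem{Le} G.~Lebeau, \emph{R\'egularit\'e du probl\`eme de Kelvin--Helmholtz pour l'\'equation d'Euler 2d}, ESAIM Control Optim. Calc. Var. 8 (2002).

\bibitem{LNS} M.~Lopes Filho, H.~Nussenzveig Lopes and S.~Schochet, \emph{A criterion for the equivalence of the Birkhoff--Rott and Euler descriptions of vortex sheet evolution}, Trans. Amer. Math. Soc. 359 (2007).

\bibitem{MS} F.~Mengual and L.~Sz\'ekelyhidi Jr., \emph{Dissipative Euler flows for vortex sheet initial data without distinguished sign}, Comm. Pure Appl. Math. 76 (2023).

\bibitem{Mo} D.~W.~Moore, \emph{The equation of motion of a vortex layer of small thickness}, Stud. Appl. Math. 58 (1978).

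\bibitem{Mu} N.~I.~Muskhelishvili, \emph{Singular Integral Equations}, Noordhoff, 1953.

\bibitem{NS} F.~Noisette and L.~Sz\'ekelyhidi Jr., \emph{Mixing solutions for the Muskat problem with variable speed}, J. Evol. Equ. 21 (2021).

\bibitem{SSBF} C.~Sulem, P.-L.~Sulem, C.~Bardos and U.~Frisch, \emph{Finite time analyticity for the two and three dimensional Kelvin--Helmholtz instability}, Comm. Math. Phys. 80 (1981).

\bibitem{Sz} L.~Sz\'ekelyhidi Jr., \emph{Weak solutions to the incompressible Euler equations with vortex sheet initial data}, C. R. Math. Acad. Sci. Paris 349 (2011).

\bibitem{Wu02} S.~Wu, \emph{Recent progress in mathematical analysis of vortex sheets}, Proc. ICM (Beijing, 2002), Vol. III; arXiv:math/0304399.

\bibitem{Wu06} S.~Wu, \emph{Mathematical analysis of vortex sheets}, Comm. Pure Appl. Math. 59 (2006).

\end{thebibliography}

\end{document}
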